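\documentclass[a4paper,11pt]{amsproc}
\usepackage{amssymb,amsmath,amsthm,lmodern}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\twr}{\mathrm{twr}}
\newcommand{\eps}{\varepsilon}

\title{Multicolor vector space Ramsey numbers over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multicolor vector space Ramsey numbers satisfy
\[R_q(t;k)\leq \twr_3\bigl(2^{Cqt^2}k\bigr)\]
for every prime power $q$ and all $t,k\geq 2$, where $C$ is an absolute constant.
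They are therefore at most doubly exponential in the number of colors, and are bounded by a tower of height four in all three parameters.
Bishnoi and Kucheriya obtained a tower of height $2^{t-1}-1$ for $q=2$ and asked for a height independent of $k$ over larger fields.
Our main tool is a local inverse theorem for the Gowers norms with polynomial bounds, which holds in every characteristic and has a self-contained proof.
It also shows that a subset of $\F_q^n$ with no $t$-dimensional affine subspace has density $O_{q,t}((\log n)^{-c})$, where $c=C^{-qt}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the quantitative form of Ramsey's theorem for vector spaces over a finite field $\F_q$.
The points of the projective space $\mathrm{PG}(n-1,q)$ are the one-dimensional subspaces of $\F_q^n$.
For $t,k\geq 2$, let $R_q(t;k)$ be the smallest $n$ such that, however these points are colored with $k$ colors, some $t$-dimensional subspace of $\F_q^n$ has all its points in one color.
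We write $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$, and we take $\log$ to base two.

Graham, Leeb, and Rothschild~\cite{GLR} proved that $R_q(t;k)$ is finite.
For general $q$, the standard bounds come from iterating the Hales--Jewett theorem~\cite{Shelah,Spencer} and are far larger than towers.
More is known over the two smallest fields.
For $q=2$, Taylor's work~\cite{Taylor} gives a tower of height $2k(t-1)$.
Frederickson and Yepremyan~\cite{FY} obtained height $(k-1)(t-1)+1$ for $q\in\{2,3\}$.
Bishnoi and Kucheriya~\cite{BK} then used simplex codes to prove
\[R_2(t;k)\leq \twr_{2^{t-1}-1}(c_tk\log k).\]
They asked whether a height independent of $k$ is possible for $q=3$, and raised the problem of treating larger fields.
We show that height three suffices for every $q$ and every $t$.

\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every prime power $q$ and all $t,k\geq2$,
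\[R_q(t;k)\leq \twr_3\bigl(2^{Cqt^2}k\bigr)=\twr_4(Cqt^2+\log k).\]
\end{Theorem}

In particular, the diagonal number $R_q(t;2)$ is bounded by a tower of fixed height.
For $q=2$ and fixed $t\geq3$, Theorem~\ref{thm:main} also improves on~\cite{BK} as $k\to\infty$.

We deduce Theorem~\ref{thm:main} from a statement about the functions that obstruct Gowers uniformity.
Call a real function \emph{bounded} if it takes values in $[-1,1]$, and put $\Omega_d=\{0,1\}^d\setminus\{0\}$.
A \emph{dual function of degree $d$} on an affine space $X$ over $\F_q$ is a function
\begin{equation}\label{eq:dual}
g(x)=\E_{h\in G^d}\;v(h)\prod_{\omega\in\Omega_d}f_\omega\bigl(\pi(x)+\omega\cdot h\bigr),
\end{equation}
where $G$ is a finite vector space over $\F_q$, the map $\pi:X\to G$ is affine, and $v$ and the $f_\omega$ are bounded.
Any family of such functions is nearly constant on a subspace of polynomial dimension.

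\begin{Theorem}\label{thm:flat}
There is an absolute constant $C_0$ such that the following holds with $a_d=2^{C_04^d}$.
Let $d\geq 0$ and $P\geq\max\{q,100\}$ be integers, and let $X$ be an affine space over $\F_q$ with $\dim X\geq P^{a_d}$.
Given at most $P$ dual functions of degree $d$ on $X$, there is a random $P$-dimensional affine subspace $Y\subseteq X$ such that
\begin{enumerate}
\item a uniformly random point of $Y$ is within total variation distance $1/P$ of a uniformly random point of $X$;
\item each of the given functions $g$ satisfies $\E_Y\min_c\E_{y\in Y}|g(y)-c|\leq 1/P$.
\end{enumerate}
\end{Theorem}

This plays the role that Gowers's local inverse theorem~\cite{Gowers} plays in the integers.
Chapman and Prendiville~\cite{CP} and Sanders~\cite{Sanders} used that theorem to prove doubly exponential bounds for partition regular systems, and our deduction of Theorem~\ref{thm:main} adapts their strategy.
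Over finite fields, quantitative global inverse theorems in high characteristic are due to Gowers and Mili\'cevi\'c~\cite{GM} and, with quasipolynomial bounds, to Mili\'cevi\'c~\cite{Mil}.
Their underlying structure theorems hold in every characteristic and may offer another route to a bounded height for fixed $q$ and $t$, with constants that depend on the degree in an unspecified way.
Our proof uses neither these results nor any Freiman-type theorem.

Theorem~\ref{thm:main} can be read as a lower bound on the chromatic number $\chi_q(t;n)$ of~\cite{BCR}, which is the least $k$ that allows a $k$-coloring of $\mathrm{PG}(n-1,q)$ with no monochromatic $t$-dimensional vector subspace.
Since $n<R_q(t;\chi_q(t;n))$, we get the following.

\begin{Corollary}
For every prime power $q$ and all $n\geq t\geq2$, we have $\chi_q(t;n)\geq 2^{-Cqt^2}\log\log n$.
\end{Corollary}

The same method gives an explicit bound in the density theorem of Furstenberg and Katznelson~\cite{FK}.
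Much stronger bounds are known for $q\in\{2,3\}$; see~\cite{FY}.

\begin{Theorem}\label{thm:density}
There is an absolute constant $C$ such that, for every prime power $q$, every $t\geq1$ and every $0<\alpha\leq 1/2$, the following holds.
If $\log n\geq\alpha^{-C^{qt}}$, then every subset of $\F_q^n$ of density at least $\alpha$ contains a $t$-dimensional affine subspace.
\end{Theorem}

Section~\ref{sec2} fixes notation and proves three lemmas.
Section~\ref{sec3} contains the proofs of the theorems above, and Section~\ref{sec4} lists two open problems.

\section{Background and some useful lemmas}\label{sec2}

From now on $\F=\F_q$, a \emph{flat} is an affine subspace, and $P$ is an integer with $P\geq\max\{q,100\}$.
The letter $C$ denotes absolute constants that may change between occurrences.
For a set or multiset $X$ we write $\|f\|_X=\E_{x\in X}|f(x)|$, and inner products of functions are normalized in the same way.
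A random flat $Y\subseteq X$ is \emph{$\delta$-uniform} if a uniformly random point of $Y$ is within total variation distance $\delta$ of uniform on $X$.
These errors add when we pass to a random subflat of a random flat.
A uniformly random subflat of a given dimension is $0$-uniform.

We use two standard facts about a sample of $\ell$ independent points.
The second follows from Hoeffding's lemma.
\begin{itemize}
\item[(S1)] For a function with values in the unit ball of a Euclidean space, the expected distance between the sample mean and the true mean is at most $\ell^{-1/2}$.
\item[(S2)] For $M$ functions with values in $[0,2]$, the largest difference between a sample mean and the corresponding true mean has expectation at most $\sqrt{2\ln(2M)/\ell}$.
\end{itemize}

For $D\geq1$, the Gowers norm of a real function on a vector space $V$ is given by
\[\|f\|_{U^D}^{2^D}=\E_{x\in V,\,h\in V^D}\prod_{\omega\in\{0,1\}^D}f(x+\omega\cdot h).\]
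It is defined on flats by translation.
If $b_1,\dots,b_D$ are bounded and $b_i$ does not depend on $u_i$, then $D$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:gvn}
\Bigl|\E_{u\in V^D}f(u_1+\dots+u_D)\prod_{i=1}^Db_i(u)\Bigr|\leq\|f\|_{U^D};
\end{equation}
see \cite[Appendix B]{GT}.
In particular, $|\E f|\leq\|f\|_{U^D}$.

A \emph{cube function} of degree $D$ on $V$ is a dual function of degree $D$ with $G=V$, $\pi=\mathrm{id}$ and $v=1$.
Let $\cD_D$ be the convex hull of these functions, so that $\cD_0=\{1\}$.
Taking every $f_\omega$ equal to $f$ shows that
\begin{equation}\label{eq:witness}
\max_{\Phi\in\cD_D}\langle f,\Phi\rangle\geq\|f\|_{U^D}^{2^D}\qquad\text{for every bounded }f.
\end{equation}

Our induction needs one more class of functions.
A \emph{correlation of order $d$ and size $r2^d$} on a flat $X$ is a function with a given representation
\[g(x)=\E_{h\in G^d}\prod_{\omega\in\Omega_d}\prod_{i=1}^rf_{\omega,i}\bigl(\pi_i(x)+\omega\cdot h\bigr),\]
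where the $\pi_i:X\to G$ are affine and the $f_{\omega,i}$ are bounded.
It is \emph{aligned} on a subspace $U$ if the linear parts of the $\pi_i$ agree on $U$.
Restricting a dual function or a correlation to a flat preserves its degree, order and size.

The first lemma lowers the order of a correlation.
Decompositions of this kind appear in Tao's work on uniformly almost periodic functions~\cite{Tao}.

\begin{Lemma}\label{lem:split}
Let $g$ be a correlation of order $d\geq1$ on $U\oplus U'$ that is aligned on $U$.
Then
\[g(u+u')=\E_{z\in G}\;c_z(u')\,g_z(u+u')\qquad(u\in U,\ u'\in U'),\]
where $c_z$ is bounded and $g_z$ is a correlation of order $d-1$ and of the same size as $g$.
Moreover, $g_z$ is aligned on each subspace of $U'$ on which $g$ is aligned.
For fixed $u'$, both $g$ and $g_z$ are dual functions of $u$ of degree $d-1$.
\end{Lemma}

\begin{proof}
Write $\pi_i(u+u')=\pi(u)+\pi_i(u')$ and substitute $h_d=z-\pi(u)$.
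This gives the identity with $c_z(u')=\prod_if_{(0,\dots,0,1),i}(\pi_i(u')+z)$ and
\[g_z(u+u')=\E_{h\in G^{d-1}}\prod_{\omega\in\Omega_{d-1}}\prod_{i=1}^r
f_{(\omega,0),i}\bigl(\pi_i(u+u')+\omega\cdot h\bigr)\,
f_{(\omega,1),i}\bigl(\pi_i(u')+z+\omega\cdot h\bigr).\]
The claims on order, size and alignment can be read from this formula.
For fixed $u'$, the factors $f_{(\omega,1),i}$ form a bounded weight $v_z(h)$, so $g_z$ has the form~\eqref{eq:dual}.
So does $g$, with the weight $\E_zc_z(u')v_z(h)$.
\end{proof}

The second lemma says that a correlation has an approximate description whose length is polynomial in the dimension.
We recover the function one dimension at a time, by the method of empirical risk minimization from learning theory.

\begin{Lemma}\label{lem:net}
Let $s\geq1$ and let $X$ be a flat of dimension at most $P$.
There is a set $\cN$ of bounded functions on $X$, with $\log|\cN|\leq P^{C^s}$, such that every correlation of size at most $s$ is within $1/P$ of a member of $\cN$ in the norm $\|\cdot\|_X$.
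\end{Lemma}

\begin{proof}
We may assume that $X=V$ is a vector space with a basis $v_1,\dots,v_m$, where $m\geq1$.
For $0<\eps\leq1$, let $E_D(\eps)$ be the logarithm of the smallest size of an $\eps$-net for $\cD_D$ that consists of bounded functions.
We first show that
\begin{equation}\label{eq:entropy}
E_D(\eps)\leq(qm/\eps)^{CD^2}.
\end{equation}

Let $F\in\cD_D$ with $D\geq1$, and write $F^x(w)=F(x+w)$.
The substitution $h_D=z-w$ gives
\[F^x(w)=\E_\theta\, c_\theta(x)F_{\theta,w}(x),\]
where $c_\theta$ is bounded and $F_{\theta,w}\in\cD_{D-1}$.
Here $\theta$ consists of $z$ and the index of the convex combination, so its distribution does not depend on $x$ or $w$.

Put $\eta=\eps/(10m)$ and $\ell=\lceil\eta^{-2}\rceil$.
Fix an $\eta$-net $\Gamma$ of $[-1,1]$ with $|\Gamma|\leq2/\eta$, and put $M=|\Gamma|^\ell$.
Also fix a smallest $\eta$-net for $\cD_{D-1}$.
Let $V_j=\langle v_1,\dots,v_j\rangle$.
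We construct lists $\cL_j(x)$ of at most $M$ bounded functions on $V_j$ such that
\begin{equation}\label{eq:lists}
\E_{x\in V}\min_{f\in\cL_j(x)}\|F^x-f\|_{V_j}\leq(8j+1)\eta.
\end{equation}
For $j=0$ take the constants in $\Gamma$.

Suppose that $\cL_{j-1}$ is given.
Let $\cL'(x)$ consist of the functions on $V_j$ whose restriction to each coset $\lambda v_j+V_{j-1}$ is the translate of a member of $\cL_{j-1}(x+\lambda v_j)$.
These lists have size at most $M^q$ and satisfy~\eqref{eq:lists} with $(8j-7)\eta$ on the right.
Sample a multiset $S$ of $\lceil2\eta^{-2}\ln(2M^q)\rceil$ points of $V_j$, and sample $\theta_1,\dots,\theta_\ell$.
For $w\in S$, let $\tilde F_{i,w}$ be a member of the fixed net within $\eta$ of $F_{\theta_i,w}$.
For $b\in\Gamma^\ell$, define $f_{x,b}(w)=\E_{i}\,b_i\tilde F_{i,w}(x)$ on $S$.
For each $b$, put in $\cL_j(x)$ the member of $\cL'(x)$ closest to $f_{x,b}$ in $\|\cdot\|_S$, breaking ties by a fixed rule.

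Let $b$ be obtained by rounding $(c_{\theta_i}(x))_i$, and let $\hat f$ be the member chosen for this $b$.
By the triangle inequality,
\begin{align*}
\|F^x-\hat f\|_{V_j}\leq{}&\min_{f\in\cL'(x)}\|F^x-f\|_{V_j}+2\|F^x-f_{x,b}\|_S\\
&+2\max_{f\in\cL'(x)}\bigl|\|F^x-f\|_S-\|F^x-f\|_{V_j}\bigr|.
\end{align*}
Average over $x$ and the samples.
The second term contributes at most $6\eta$, since the sampling of $\theta$, the rounding and the net each cause an error of at most $\eta$.
The third contributes at most $2\eta$ by (S2).
Hence~\eqref{eq:lists} holds for some choice of the samples.

Taking $j=m$, we see that $F$ is within $\eps$ of a translate of a member of some $\cL_m(x)$.
The lists $\cL_j$ depend on $F$ only through $\cL_{j-1}$, $S$ and the functions $\tilde F_{i,w}$.
Counting all these choices gives
\begin{align*}
1+E_D(\eps)&\leq 1+m|S|\bigl(m\log q+\ell E_{D-1}(\eta)\bigr)+m\log q+\log M\\
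&\leq(qm/\eps)^C\bigl(1+E_{D-1}(\eps/(10m))\bigr).
\end{align*}
Since $E_0=0$, this proves~\eqref{eq:entropy}.

Now let $g$ be a correlation of size at most $s$, so that its integrand has at most $s$ factors.
For each factor $f_{\omega,i}$, choose $l$ with $\omega_l=1$.
The factor is unchanged if we add $u\in V$ to $x$ and subtract $\pi_i(u)-\pi_i(0)$ from $h_l$.
Make these shifts for all the factors at once, with independent random vectors $u$.
Then~\eqref{eq:gvn} gives $\langle f,g\rangle\leq\|f\|_{U^s}$ for every $f$.
Put $\eps=1/(2P)$ and $\Lambda=\eps^{-2^s}$.
By the minimax theorem and~\eqref{eq:witness}, with $f$ ranging over bounded functions,
\[\min_{\Phi\in\cD_s}\|g-\Lambda\Phi\|_V=\max_f\min_{\Phi\in\cD_s}\langle f,g-\Lambda\Phi\rangle
\leq\max_f\bigl(\|f\|_{U^s}-\Lambda\|f\|_{U^s}^{2^s}\bigr)\leq\eps.\]
We obtain $\cN$ by taking an $(\eps/\Lambda)$-net for $\cD_s$, multiplying by $\Lambda$, and truncating to $[-1,1]$.
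The bound on $|\cN|$ follows from~\eqref{eq:entropy}.
\end{proof}

The third lemma produces the flats that we are looking for.
It uses the sunflower lemma of Erd\H{o}s and Rado~\cite{ER}: among more than $w!(q-1)^w$ sets of size $w$, there are $q$ sets whose pairwise intersections all coincide.
The device of permuting symbols among interchangeable blocks goes back to K\v{r}\'i\v{z}~\cite{Kriz}.
Choosing a small random set of coordinates to preserve uniformity is an idea from~\cite{Polymath}.

\begin{Lemma}\label{lem:sunflower}
Let $m\geq1$, $0<\eps,\delta\leq1$ and $N\geq2^{14}m^2q^7\eps^{-8}\delta^{-2}$.
Let $\rho$ be a pseudometric on $\F^N$ and let $e_1,\dots,e_N$ be nonnegative functions on $\F^N$.
Suppose that
\begin{enumerate}
\item every set with pairwise distances greater than $2\eps$ has at most $2^{6/\eps^2}$ points;
\item if $y_j=y'_j$, and $\tilde y,\tilde y'$ arise from $y,y'$ by giving this coordinate a new common value, then
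\[|\rho(y,y')-\rho(\tilde y,\tilde y')|\leq e_j(y)+e_j(y')+e_j(\tilde y)+e_j(\tilde y').\]
\end{enumerate}
Put $\beta=\sum_j(\E\, e_j^2)^{1/2}$.
Then there is a $\delta$-uniform random $m$-dimensional flat $Z\subseteq\F^N$ with
\[\E_Z\E_{y,y'\in Z}\,\rho(y,y')\leq80qm(\eps+\beta).\]
\end{Lemma}

\begin{proof}
Put $w=\lceil7q/\eps^2\rceil$ and $M=2mqw^2$, so that $N\geq qM^2/\delta^2$.
Let $I$ be a uniformly random $M$-subset of $[N]$.
Write points as $(a,c)$ with $a\in\F^I$, and let $c\in\F^{[N]\setminus I}$ be uniform.
For any rule $I\mapsto a(I)$, the density $\nu$ of the random point $(a(I),c)$ satisfies
\[\E\,\nu^2\leq\E_{I,I'}\,q^{|I\cap I'|}\leq(1+qM/N)^M\leq1+2\delta^2,\]
where $I'$ is an independent copy of $I$.
Hence this point is within total variation distance $\delta$ of uniform.
By convexity, the same holds for a randomized rule.
Also, the Cauchy--Schwarz inequality shows that
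\[\eta=\eta(I)=\sum_{j=1}^N\max_{a\in\F^I}\E_c\,e_j(a,c)\quad\text{satisfies}\quad\E_I\,\eta\leq2\beta.\]

Fix $I$ and define the pseudometric $\bar\rho(a,a')=\E_c\,\rho((a,c),(a',c))$ on $\F^I$.
Applying (2) to one coordinate at a time gives the following property.
\begin{itemize}
\item[$(*)$] If we alter $a$ and $a'$ in the same way on coordinates where they agree, then $\bar\rho(a,a')$ changes by at most $4\eta$.
\end{itemize}

We next partition $\F^I$ into few classes of small diameter.
Move from $(a,c)$ to $(a,c')$, with $c'$ uniform, by changing the coordinates $j\notin I$ in increasing order.
Let $E(a,c)$ be the expected sum, over these $j$, of the values of $e_j$ just before and just after the change of coordinate $j$.
Then $\E_cE(a,c)\leq2\eta$, and (2) gives
\[\bar\rho(a,a')\leq\rho\bigl((a,c),(a',c)\bigr)+E(a,c)+E(a',c).\]
Let $T\subseteq\F^I$ be a maximal set with pairwise $\bar\rho$-distances greater than $2\eps+8\eta$.
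By Markov's inequality, there is a $c$ such that $E(a,c)\leq4\eta$ for at least half of the points $a\in T$.
Thus $|T|\leq2^{7/\eps^2}$ by (1).
Assigning each point to a nearest member of $T$ partitions $\F^I$ into at most $2^{7/\eps^2}$ classes of diameter at most $4\eps+16\eta$.

Split $I$ into $m$ parts of size $2qw^2$, and consider one part.
Color each of its $w$-subsets $S$ by the classes of the $q$ points $\lambda1_S$, $\lambda\in\F$.
There are at most $2^w$ colors and at least $(2qw)^w$ subsets, so some color contains a sunflower of $q$ sets.
Removing the common intersection leaves disjoint nonempty sets $S_\mu$, which we index by $\mu\in\F$.
Suppose that $a\in\F^I$ is constant on $S_\mu$ and zero on $S_{\mu'}$.
By $(*)$, exchanging these two values moves $a$ by at most $4\eps+20\eta$ in $\bar\rho$.
Every permutation of $\F$ is a product of at most $2q$ transpositions that involve $0$.
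Therefore, any two ways of placing the elements of $\F$ bijectively on the sets $S_\mu$ are connected by at most $2q$ such exchanges.

Let $S_\mu^i$ denote the sets found in the $i$th part, and put
\[A_I=\Bigl\{\sum_{i=1}^m\sum_{\mu\in\F}(\lambda_i+\mu)1_{S_\mu^i}:\lambda_1,\dots,\lambda_m\in\F\Bigr\}.\]
This is an $m$-dimensional flat of $\bar\rho$-diameter at most $2qm(4\eps+20\eta)$.
The random flat $Z=A_I\times\{c\}$ has the required properties.
\end{proof}

\section{Main result}\label{sec3}

We prove Theorem~\ref{thm:flat} by induction on the degree.
The idea is to split the space into many blocks and attach to the given functions a pseudometric whose defining kernel has lower degree.
By induction we can shrink the blocks until the distance between two points hardly depends on the coordinates in which they agree.
Lemma~\ref{lem:sunflower} then applies.
The number of blocks will be large, so it is essential to shrink all of them with only one polynomial loss in dimension.
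Lemma~\ref{lem:net} makes this possible.

A \emph{box} is a product $Y=Y_1\times\dots\times Y_N$ of flats, called its sides.
For bounded $g$ and $J\subseteq[N]$, let $\Delta_J(g;Y)$ be the distance in $\|\cdot\|_Y$ from $g$ to the bounded functions that do not depend on the coordinates in $J$.
We use the subscripts $j$ and ${\geq}j$ in the obvious way, and write $\Delta(g;Y)$ for the distance to the constants.
The quantity $\Delta_J$ is convex and $1$-Lipschitz in $g$, and it satisfies $\Delta_J(gg';Y)\leq\Delta_J(g;Y)+\Delta_J(g';Y)$.
If $g^{(x)}$ denotes $g$ with the coordinates in $J$ frozen at those of $x$, then
\begin{equation}\label{eq:freeze}
\Delta_J(g;Y)\leq\E_{x\in Y}\|g-g^{(x)}\|_Y\leq2\Delta_J(g;Y).
\end{equation}
Freezing one coordinate at a time gives $\Delta_J\leq2\sum_{j\in J}\Delta_j$.
Finally, passing to a $\delta$-uniform random sub-box increases the expected values of $\|g-g'\|_Y$ and $\Delta_J(g;Y)$ by at most $2\delta$.

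\begin{Lemma}\label{lem:pass}
There is an absolute integer constant $C_1$ with the following property.
Suppose that Theorem~\ref{thm:flat} holds in degree $d$.
Let $N\leq P$, and let $W_1\times\dots\times W_N$ be a box whose sides have dimension at least $P^{C_1^sa_d}$.
For each $j$, suppose we are given at most $P$ correlations $\kappa$ of size at most $s$ on $W_1\times\dots\times W_j$, each of which is a dual function of $y_j$ of degree $d$ when the other coordinates are fixed.
Then there is a $(1/P)$-uniform random box $Y$, with sides of dimension $P$, such that $\E\,\Delta_j(\kappa;Y)\leq1/P$ for every $j$ and every $\kappa$ given for $j$.
\end{Lemma}

\begin{proof}
Put $\eta=P^{-3}$.
Suppose that $Y_1,\dots,Y_{j-1}$ have been chosen, and let $X$ be their product.
Since $\dim X\leq P^2$, Lemma~\ref{lem:net} gives an $\eta$-net $\cN$ for the correlations of size at most $s$ on $X$, with $\log|\cN|\leq P^{3C^s}$.
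Sample a multiset $S$ of $\lceil2\eta^{-2}\ln(2|\cN|^2)\rceil$ points of $X$.
By (S2), the quantity
\[\xi=\max_{f,f'\in\cN}\bigl|\|f-f'\|_X-\|f-f'\|_S\bigr|\]
has expectation at most $\eta$.

Apply Theorem~\ref{thm:flat}, with parameter $P|S|\leq P^{C_1^s}$, to the functions $\kappa(x,\cdot)$ on $W_j$ with $x\in S$.
Let $Y_j$ be a uniformly random $P$-dimensional subflat of the result.
Given $S$ and all earlier choices, $Y_j$ is $\eta$-uniform, and $\E\,\Delta(\kappa(x,\cdot);Y_j)\leq\eta$ for $x\in S$.

Write $\kappa_w=\kappa(\cdot,w)$, and choose $\tilde\kappa_w\in\cN$ within $\eta$ of it.
For $w,w'\in W_j$ we have
\[\|\kappa_w-\kappa_{w'}\|_X\leq2\eta+\xi+\|\kappa_w-\tilde\kappa_w\|_S+\|\kappa_{w'}-\tilde\kappa_{w'}\|_S+\|\kappa_w-\kappa_{w'}\|_S.\]
Let $w,w'$ be independent uniform points of $Y_j$.
The last three terms have expectations at most $3\eta$, $3\eta$ and $2\eta$.
By~\eqref{eq:freeze}, $\E\,\Delta_j(\kappa;Y)\leq11\eta\leq1/P$.
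The complete box is $N\eta$-uniform, and $N\eta\leq1/P$.
\end{proof}

The next lemma allows the functions to depend on all the blocks.
For $V=W_1\oplus\dots\oplus W_N$, we write $W_{\geq j}=W_j\oplus\dots\oplus W_N$, and we write $y_j$ and $y_{\geq j}$ for the components of $y\in V$ in $W_j$ and $W_{\geq j}$.

\begin{Lemma}\label{lem:blocks}
Suppose that Theorem~\ref{thm:flat} holds in all degrees less than $d$, and put $b_d=\prod_{i=0}^{d-1}(8C_1^sa_i)$.
Let $V=W_1\oplus\dots\oplus W_N$, where $N\leq P$ and $\dim W_j\geq P^{b_d}$ for all $j$.
Suppose we are given at most $P$ pairs $(g,j)$, where $g$ is a correlation of order $d$ and size at most $s$ that is aligned on $W_{\geq j}$.
Then there is a $(1/P)$-uniform random box $Y$, with sides of dimension $P$, such that $\E\,\Delta_{\geq j}(g;Y)\leq1/P$ for every given pair.
\end{Lemma}

\begin{proof}
We use induction on $d$.
Correlations of order $0$ are constant, so let $d\geq1$ and put $\eta=P^{-3}$.
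For every pair $(g,j)$ and every $i\geq j$, apply Lemma~\ref{lem:split} with $U=W_i$ and with $U'$ the sum of the other blocks.
Sample a multiset $H$ of $P^6$ values of $z$.
By (S1),
\[\E\,\|g-\E_{z\in H}c_zg_z\|_V\leq\eta.\]
Here $c_z$ does not depend on $y_i$, while $g_z$ has order $d-1$ and is aligned on $W_{\geq i+1}$.
There are at most $P^8$ functions $g_z$ in total.

Apply the induction hypothesis, with parameter $P^{8C_1^sa_{d-1}}$, to the pairs $(g_z,i+1)$ with $i<N$.
Let $Y'$ be the resulting box.
Choose a uniformly random $x\in Y'$, and let $\kappa_z$ be $g_z$ with the coordinates after $i$ frozen at those of $x$.
By~\eqref{eq:freeze}, $\E\,\|g_z-\kappa_z\|_{Y'}\leq2\eta$.
By Lemma~\ref{lem:split}, $\kappa_z$ is a dual function of $y_i$ of degree $d-1$.

We may therefore apply Lemma~\ref{lem:pass} inside $Y'$, with parameter $P^8$, to the functions $\kappa_z$.
Passing to uniformly random sides of dimension $P$ gives a box $Y$ with $\E\,\Delta_i(\kappa_z;Y)\leq\eta$.
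Given the earlier choices, $Y$ is $\eta$-uniform in $Y'$, and given the samples, it is $2\eta$-uniform in $V$.
Since $c_z$ does not depend on $y_i$,
\[\Delta_i(g;Y)\leq\|g-\E_{z\in H}c_zg_z\|_Y+\E_{z\in H}\|g_z-\kappa_z\|_Y+\E_{z\in H}\Delta_i(\kappa_z;Y).\]
The three terms have expectations at most $5\eta$, $4\eta$ and $\eta$.
Summing over $i\geq j$ gives $\E\,\Delta_{\geq j}(g;Y)\leq20N\eta\leq1/P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Dual functions of degree $0$ are constant.
Let $d\geq1$, assume the theorem in all smaller degrees, and let $g_1,\dots,g_L$ be the given functions.
Put
\[s=2^{d+1},\quad N=P^{140},\quad Q=P^{320},\quad\eta=1/Q,\quad Q_1=Q^{5C_1^sa_{d-1}}.\]
Take $C_0$ to be an integer with $C_0\geq3(14+4\log C_1)$.
Since $\sum_{i<d}4^i\leq4^d/3$,
\[\log\bigl(2000\,C_1^sa_{d-1}b_d\bigr)\leq11+3d+(d+1)2^{d+1}\log C_1+2\sum_{i<d}C_04^i\leq C_04^d.\]
Hence $\dim X\geq NQ_1^{b_d}$.
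After choosing an origin, we can write $X=W_1\oplus\dots\oplus W_N$ with $\dim W_j\geq Q_1^{b_d}$ for all $j$.

\emph{The pseudometric.}
Represent $g_l$ as in~\eqref{eq:dual}, and let $\psi_l(x)\in L^2(G^d)$ be the function $h\mapsto\prod_\omega f_\omega(\pi(x)+\omega\cdot h)$.
Put $\psi=L^{-1/2}(\psi_1,\dots,\psi_L)$.
Then $\|\psi(x)\|\leq1$, and $g_l(x)=\langle\psi(x),v_l\rangle$ for a vector $v_l$ with $\|v_l\|\leq\sqrt P$.
The kernel $K(x,x')=\langle\psi(x),\psi(x')\rangle$ is an average of $L$ correlations of order $d$ and size $s$, whose affine maps are $\pi(x)$ and $\pi(x')$.
The operator $\Sigma=\E_{x\in X}\,\psi(x)\otimes\psi(x)$ is positive semidefinite and has trace at most $1$.
Define
\[\phi=\Sigma^{3/2}\psi,\qquad\rho(y,y')=\|\phi(y)-\phi(y')\|.\]

Condition (1) of Lemma~\ref{lem:sunflower} holds for every $0<\eps\leq1$.
Indeed, at most $2/\eps$ eigenvalues of $\Sigma$ exceed $\eps/2$, and the component of $\phi(y)$ orthogonal to their eigenvectors has norm at most $\eps/2$.
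A $2\eps$-separated set thus projects to an $\eps$-separated subset of a unit ball of dimension at most $2/\eps$.
It has at most $(1+2/\eps)^{2/\eps}\leq2^{6/\eps^2}$ points.

\emph{Shrinking the blocks.}
For $z\in X$ and $j\in[N]$, put $T_{z,j}(y)=\langle\Sigma\psi(y),\psi(z+y_j)\rangle$.
Then
\[T_{z,j}=\E_{w\in X}\,A_{w,j}B_{w,z,j},\]
where
\[A_{w,j}(y)=K(y,\,w+y_{\geq j}),\qquad B_{w,z,j}(y)=K(w+y_{\geq j},\,z+y_j).\]
The $L$ correlations that make up $A_{w,j}$ are aligned on $W_{\geq j}$.
Those that make up $B_{w,z,j}$ depend only on $y_{\geq j}$ and are aligned on $W_j$.
By Lemma~\ref{lem:split}, the latter are dual functions of $y_j$ of degree $d-1$.

Sample independent multisets $H$ and $H'$ of $Q^2$ points of $X$, and let $w$ range over $H$ and $z$ over $H'$.
First apply Lemma~\ref{lem:blocks}, with parameter $Q_1$, to the correlations in the functions $A_{w,j}$.
Inside the resulting box, apply Lemma~\ref{lem:pass} with parameter $Q^5$ to the correlations in the functions $B_{w,z,j}$, taking the blocks in the reverse order.
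Finally, replace each side by a uniformly random line in it.
We obtain a box $Y\cong\F^N$ that is $2\eta$-uniform given the samples, with
\[\E\,\Delta_j(A_{w,j};Y)\leq3\eta,\qquad\E\,\Delta_j(B_{w,z,j};Y)\leq\eta.\]
By (S1), we also have $\E\,\|T_{z,j}-\E_{w\in H}A_{w,j}B_{w,z,j}\|_Y\leq5\eta$.
Hence there are bounded functions $\Gamma_{z,j}$ on $Y$, not depending on $y_j$, with
\begin{equation}\label{eq:Gamma}
\E\,\E_{z\in H'}\|T_{z,j}-\Gamma_{z,j}\|_Y\leq9\eta.
\end{equation}

\emph{Verifying condition \textup{(2)}.}
For $c\in X$, put $\Sigma_c=\E_{z\in H'}\,\psi(z+c)\otimes\psi(z+c)$.
Using the Hilbert--Schmidt norm, define
\[e_j(y)=\bigl(\E_{z\in H'}|T_{z,j}(y)-\Gamma_{z,j}(y)|^2\bigr)^{1/2}+\|\Sigma_{y_j}-\Sigma\|_{\mathrm{HS}}^{1/2}.\]
By (S1), $\E\,\|\Sigma_c-\Sigma\|_{\mathrm{HS}}\leq\eta$ for each fixed $c$, so $\E\,\E_{y\in Y}\|\Sigma_{y_j}-\Sigma\|_{\mathrm{HS}}\leq5\eta$.
Together with~\eqref{eq:Gamma}, this gives $\E\,\E_{y\in Y}\,e_j(y)^2\leq46\eta$.
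The quantity $\beta$ of Lemma~\ref{lem:sunflower} therefore satisfies $\E\,\beta\leq7N\sqrt\eta\leq P^{-15}$.

Suppose that $y,y'\in Y$ have $y_j=y'_j=c$, and put $u=\Sigma(\psi(y)-\psi(y'))$.
Then $\|u\|\leq2$, and
\[\rho(y,y')^2=\langle\Sigma u,u\rangle,\qquad\E_{z\in H'}|T_{z,j}(y)-T_{z,j}(y')|^2=\langle\Sigma_cu,u\rangle.\]
The square roots of these two numbers differ by at most $2\|\Sigma_c-\Sigma\|_{\mathrm{HS}}^{1/2}$.
It follows that
\[\Bigl|\rho(y,y')-\bigl(\E_{z\in H'}|\Gamma_{z,j}(y)-\Gamma_{z,j}(y')|^2\bigr)^{1/2}\Bigr|\leq e_j(y)+e_j(y').\]
Since $\Gamma_{z,j}$ does not depend on the $j$th coordinate, condition (2) holds on $Y$.

\emph{The final flat.}
Apply Lemma~\ref{lem:sunflower} on $Y$ with $m=P$, $\eps=P^{-15}$ and $\delta=P^{-3}$.
We get a random $P$-dimensional flat $Z$ that is $2P^{-3}$-uniform in $X$ and satisfies
\[\E\,\E_{y,y'\in Z}\,\rho(y,y')\leq160P^{-13}.\]
Let $\Pi$ be the orthogonal projection onto the eigenvectors of $\Sigma$ with eigenvalue at least $P^{-6}$, and put $\tilde g_l=\langle\psi,\Pi v_l\rangle$.
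Then $|g_l-\tilde g_l|\leq\sqrt P$ everywhere, and the mean square of $g_l-\tilde g_l$ on $X$ is at most $P^{-5}$.
Thus $\E\,\|g_l-\tilde g_l\|_Z\leq3P^{-5/2}$.
Moreover, $\tilde g_l=\langle\phi,\Sigma^{-3/2}\Pi v_l\rangle$ is $P^{10}$-Lipschitz with respect to $\rho$.
We conclude that
\[\E\,\Delta(g_l;Z)\leq\E\,\E_{y,y'\in Z}|g_l(y)-g_l(y')|\leq6P^{-5/2}+160P^{-3}\leq1/P.\qedhere\]
\end{proof}

We now turn Theorem~\ref{thm:flat} into a density increment.
For a subset $A$ of a flat $X$ and $\beta>0$, a \emph{$(\beta,\eps,D)$-model} of $A$ is a function $F:X\to[0,\min\{\beta,1\}]$ with $\|1_A-F\|_{U^D}\leq\eps$.
The minimax argument below comes from the proofs of the dense model theorem in~\cite{GowersHB,RTTV}.

\begin{Lemma}\label{lem:increment}
Let $P\geq\eps^{-2^D}$, and let $U$ be a subspace of dimension at least $P^{11a_D}$.
Suppose we are given at most $P$ triples $(A,X,\beta)$, where $X$ is a coset of $U$ and $A\subseteq X$ has no $(\beta,\eps,D)$-model.
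Then there is a subspace $U'\leq U$ of dimension at least $P$ such that, for every triple, $A$ has density greater than $\beta$ on some coset of $U'$ in $X$.
\end{Lemma}

\begin{proof}
Translate each triple so that $X=U$.
We have $\beta<1$, since otherwise $1_A$ is a model.
By~\eqref{eq:witness} and the minimax theorem, there is a $\Phi\in\cD_D$ with $\langle1_A-F,\Phi\rangle\geq1/P$ for all $F:U\to[0,\beta]$.
Taking $F=\beta1_{\{\Phi>0\}}$ gives $\langle1_A-\beta,\Phi_+\rangle\geq1/P$, where $\Phi_+=\max\{\Phi,0\}$.
By (S1), some average $\Psi$ of $P^4$ cube functions has $\|\Phi-\Psi\|_U\leq P^{-2}$.
The bounded function $f=(1_A-\beta)\Psi_+$ then has $\E f\geq1/(2P)$.

Sample a multiset $S$ of $P^6$ points of $U$.
Apply Theorem~\ref{thm:flat}, with parameter $P^{11}$, to the translates by points of $S$ of the cube functions chosen for all the triples.
Let $Y$ be the resulting flat.
For each triple, the quantity
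\[\E_{y\in Y}\bigl|\E_{x\in S}f(x+y)-\E f\bigr|+\E_{x\in S}\,\Delta\bigl(\Psi(x+\cdot);Y\bigr)\]
has expectation at most $2P^{-3}$.
Fix $S$ and $Y$ so that it is less than $1/(2P)$ for every triple.

Suppose that, for some triple, $A$ has density at most $\beta$ on $x+Y$ for every $x\in S$.
Replacing $\Psi$ on $x+Y$ by its best constant approximation gives $\E_{y\in Y}f(x+y)\leq\Delta(\Psi(x+\cdot);Y)$.
Then $\E f<1/(2P)$, a contradiction.
So we can take $U'$ to be the direction space of $Y$.
\end{proof}

A \emph{chain} is a sequence of flats $X_1,X_2,\dots$ in a vector space such that $X_{j+1}$ lies in the direction space $U_j$ of $X_j$.
Note that $U_{j+1}\leq U_j$.
For $t\geq2$ and $0<\alpha\leq1$, put
\begin{equation}\label{eq:parameters}
\gamma=\frac1{8q^t},\qquad\eps=(\alpha/2)^{3q^t},\qquad D=(t-1)(q-1)+1.
\end{equation}

\begin{Lemma}\label{lem:count}
Let $X_1,\dots,X_t$ be a chain, and let $A_j\subseteq X_j$ have density $\alpha_j\geq\alpha$.
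Suppose that, for every $j<t$ and every coset $X\subseteq X_j$ of $U_t$, the subset $A_j\cap X$ of $X$ has a $((1+\gamma)\alpha_j,\eps,D)$-model.
Choose $x_j\in X_j$ uniformly and independently.
Then, with probability at least $\frac12(\alpha/2)^{q^t}$, we have $x_j+\langle x_{j+1},\dots,x_t\rangle\subseteq A_j$ for every $j$.
\end{Lemma}

\begin{proof}
Let $v$ range over the vectors of $\F^t$ whose first nonzero coordinate is $1$, and let $j(v)$ be the position of that coordinate.
There are fewer than $q^t$ such vectors.
Put $x_v=\sum_iv_ix_i\in X_{j(v)}$.
The probability in question is $\E\prod_v1_{A_{j(v)}}(x_v)$.
For $j<t$, combine the models into a function $F_j$ on $X_j$, and put $F_t=1_{A_t}$.

We claim that replacing the factors $1_{A_{j(v)}}(x_v)$ by $F_{j(v)}(x_v)$, one at a time, changes the average by at most $\eps$ in each step.
Fix $v$ with $j=j(v)<t$.
Let $\xi_1,\dots,\xi_D$ be the linear forms
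\[v'\mapsto v'_j\qquad\text{and}\qquad v'\mapsto v'_j-\mu^{-1}(v'_i-v_iv'_j)\quad(i\neq j,\ \mu\in\F\setminus\{0\}).\]
Each takes the value $1$ at $v$, and every $v'$ that is not a multiple of $v$ is a zero of at least one of them.
Write $\xi_l(v')=\sum_i\xi_{l,i}v'_i$, and add $\sum_l\xi_{l,i}u_l$ to each $x_i$, where $u_1,\dots,u_D\in U_t$ are uniform and independent.
This preserves the distribution of $(x_1,\dots,x_t)$.
It adds $u_1+\dots+u_D$ to $x_v$, while every other $x_{v'}$ does not depend on some $u_l$.
The claim now follows from~\eqref{eq:gvn}.

For $j<t$, we have $F_j\leq(1+\gamma)\alpha_j$ and $\E F_j\geq\alpha_j-\eps\geq(1-\gamma)\alpha_j$.
By Markov's inequality, $F_j<\alpha_j/2$ on at most a $4\gamma$ fraction of $X_j$.
Given $x_t$, each $x_v$ with $j(v)<t$ is uniform on $X_{j(v)}$.
So, with conditional probability at least $1/2$, all the corresponding factors are at least $\alpha/2$.
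Hence $\E\prod_vF_{j(v)}(x_v)\geq(\alpha/2)^{q^t}$.
The total error is at most $q^t\eps\leq\frac12(\alpha/2)^{q^t}$, which completes the proof.
\end{proof}

We can now bound the Ramsey numbers.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the parameters~\eqref{eq:parameters} with $\alpha=1/(25k^2)$, and put $P_0=\eps^{-2^D}$ and $a=11a_D+1$.
Note that $P_0\geq\max\{q,k,100\}$.
Suppose that the points of $\mathrm{PG}(n-1,q)$ are $k$-colored with no monochromatic $t$-dimensional vector subspace.
Give each nonzero vector of $\F^n$ the color of its point.

For each color $i$ and each integer $\ell\geq1$ with $2^{-\ell}\geq\alpha$, we maintain a chain of at most $t-1$ flats, on each of which color $i$ has density at least $2^{-\ell}$.
We also maintain a subspace $U$ that lies in the direction space of every flat in every chain.
Initially $U=\F^n$ and all the chains are empty.
Suppose that $\dim U\geq P^a$ for an integer $P\geq P_0$.
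We describe a step after which $\dim U\geq P$.

Choose a hyperplane $U^*$ of $U$ and a coset $X^*\neq U^*$ of it in $U$.
For some $\ell\geq1$, at least $2^{\ell/2}/5$ colors have density in $(2^{-\ell},2^{1-\ell}]$ on $X^*$.
Otherwise the densities would sum to less than $\frac25\sum_{\ell\geq1}2^{-\ell/2}<1$.
Since there are only $k$ colors, $2^{-\ell}\geq\alpha$.
Call $\ell$ the \emph{type} of the step, and append $X^*$ to the chain $(i,\ell)$ for each of these colors $i$.

Consider a chain $X_1,\dots,X_t$ that has just reached length $t$.
Let $A_j$ be the set of vectors of its color in $X_j$, and let $\alpha_j$ be the density of $A_j$.
The conclusion of Lemma~\ref{lem:count} cannot hold.
Indeed, as $0$ is uncolored, the vectors $x_1,\dots,x_t$ would be linearly independent, and their span would be monochromatic.
So there are $j<t$ and a coset $X\subseteq X_j$ of $U^*$ such that $A_j\cap X$ has no $((1+\gamma)\alpha_j,\eps,D)$-model.

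Choose one such triple for each chain of length $t$, and apply Lemma~\ref{lem:increment} to all of them at once to obtain $U'\leq U^*$.
In each of these chains, replace $X_j$ by the coset of $U'$ on which the density exceeds $(1+\gamma)\alpha_j$, and delete the later flats.
Finally, replace $U$ by $U'$, or by $U^*$ if no chain reached length $t$.
All the required properties are preserved.

It remains to count the steps.
To a chain $(i,\ell)$, assign the sequence of length $t-1$ whose $j$th entry is $1+\lfloor\log_{1+\gamma}(2^\ell\alpha_j)\rfloor$ if the chain has a $j$th flat, and $0$ otherwise.
There are at most $(18q^t\ell)^{t-1}$ such sequences.
Whenever a chain takes part in a step, its sequence increases lexicographically.
A step of type $\ell$ involves at least $2^{\ell/2}/5$ of the $k$ chains with that value of $\ell$.
Hence the number of steps is at most
\[\sum_{\ell\geq1}5k\,2^{-\ell/2}(18q^t\ell)^{t-1}<R\]
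for an integer $R\leq2^{Cqt^2}k$.
If $n\geq P_0^{a^R}$, then we can perform $R$ steps, which is a contradiction.
Since $D\leq qt$, we have $\log a\leq C4^{qt}$, and therefore
\[\log\log R_q(t;k)\leq R\log a+\log\log P_0\leq2^{Cqt^2}k.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Use the parameters~\eqref{eq:parameters} with $t+1$ in place of $t$, and put $P_0=\lceil\eps^{-2^D}\rceil$ and $a=11a_D$.
Suppose that $A$ has density at least $\alpha$ and contains no $t$-dimensional flat.

Let $X$ be a flat on which $A$ has density $\alpha'\geq\alpha$, and let $U$ be its direction space.
Assume that $\dim U\geq P^a$ with $P\geq P_0$.
Consider the chain $X,U,\dots,U$ of length $t+1$, with the sets $A\cap X,U,\dots,U$.
Random vectors $x_2,\dots,x_{t+1}\in U$ are linearly dependent with probability at most $q^{t-P_0}\leq\eps$, which is less than $\frac12(\alpha/2)^{q^{t+1}}$.
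So the conclusion of Lemma~\ref{lem:count} fails, and $A\cap X$ has no $((1+\gamma)\alpha',\eps,D)$-model.
By Lemma~\ref{lem:increment}, $A$ has density greater than $(1+\gamma)\alpha'$ on a flat of dimension at least $P$.

This step cannot be repeated $R=\lceil16q^{t+1}\log(1/\alpha)\rceil$ times.
Starting from $X=\F^n$, we conclude that $\log n<a^R\log P_0\leq\alpha^{-C^{qt}}$.
\end{proof}

\section{Conclusion}\label{sec4}

A large gap remains, since the lower bounds on $R_q(t;k)$ in~\cite{BCR} are linear in $k$.
For fixed $q$ and $t$, our double exponential has a single source: the proof takes $O(k)$ steps, and each step replaces the dimension by a fixed power of it.
Such a loss is unavoidable in Theorem~\ref{thm:flat}, as random polynomial phases show.
A substantially better bound would probably require working on the level sets of dual functions without passing to subspaces.

\begin{Question}
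Is $R_q(t;k)$ bounded by a polynomial in $k$ for every fixed prime power $q$ and every fixed $t$?
\end{Question}

The theorem of Graham, Leeb, and Rothschild also covers colorings of $r$-dimensional subspaces, which we have not treated.
For $r\geq2$, the obstructions to uniformity include arbitrary functions of one of the $r$ basis vectors.
Lemma~\ref{lem:net} has no analog for these, so our argument does not apply.

\begin{Question}
For colorings of $r$-dimensional subspaces, are the vector space Ramsey numbers bounded by a tower whose height depends only on $r$?
\end{Question}

\begin{thebibliography}{99}

\bibitem{BCR} A.~Bishnoi, W.~Cames van Batenburg, and A.~Ravi, \emph{The chromatic number of finite projective spaces}, arXiv:2512.01760.

\bibitem{BK} A.~Bishnoi and G.~Kucheriya, \emph{Multicolor vector space Ramsey numbers over the binary field}, arXiv:2607.17263.

\bibitem{CP} J.~Chapman and S.~Prendiville, \emph{On the Ramsey number of the Brauer configuration}, Bull. Lond. Math. Soc. \textbf{52} (2020).

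\bibitem{ER} P.~Erd\H{o}s and R.~Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. \textbf{35} (1960).

\bibitem{FY} B.~Frederickson and L.~Yepremyan, \emph{Vector space Ramsey numbers and weakly Sidorenko affine configurations}, arXiv:2308.13489.

\bibitem{FK} H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for IP-systems and combinatorial theory}, J. Analyse Math. \textbf{45} (1985).

\bibitem{Gowers} W.~T.~Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{GowersHB} W.~T.~Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010).

\bibitem{GM} W.~T.~Gowers and L.~Mili\'cevi\'c, \emph{An inverse theorem for Freiman multi-homomorphisms}, arXiv:2002.11667.

\bibitem{GLR} R.~L.~Graham, K.~Leeb, and B.~L.~Rothschild, \emph{Ramsey's theorem for a class of categories}, Adv. Math. \textbf{8} (1972).

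\bibitem{GT} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. (2) \textbf{171} (2010).

\bibitem{Kriz} I.~K\v{r}\'i\v{z}, \emph{Permutation groups in Euclidean Ramsey theory}, Proc. Amer. Math. Soc. \textbf{112} (1991).

\bibitem{Mil} L.~Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $\mathsf{U}^k(\F_p^n)$ norm in the high characteristic}, arXiv:2609.33733.

\bibitem{Polymath} D.~H.~J.~Polymath, \emph{A new proof of the density Hales--Jewett theorem}, Ann. of Math. (2) \textbf{175} (2012).

\bibitem{RTTV} O.~Reingold, L.~Trevisan, M.~Tulsiani, and S.~Vadhan, \emph{Dense subsets of pseudorandom sets}, Proc. 49th IEEE Symposium on Foundations of Computer Science (2008).

\bibitem{Sanders} T.~Sanders, \emph{Bootstrapping partition regularity of linear systems}, arXiv:1904.07581.

\bibitem{Shelah} S.~Shelah, \emph{Primitive recursive bounds for van der Waerden numbers}, J. Amer. Math. Soc. \textbf{1} (1988).

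\bibitem{Spencer} J.~Spencer, \emph{Ramsey's theorem for spaces}, Trans. Amer. Math. Soc. \textbf{249} (1979).

\bibitem{Tao} T.~Tao, \emph{A quantitative ergodic theory proof of Szemer\'edi's theorem}, Electron. J. Combin. \textbf{13} (2006).

\bibitem{Taylor} A.~D.~Taylor, \emph{Bounds for the disjoint unions theorem}, J. Combin. Theory Ser. A \textbf{30} (1981).

\end{thebibliography}

\end{document}
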